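# Four-dimensional TQFTs that detect exotic smooth structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct oriented four-dimensional topological quantum field theories, in the strict sense of Atiyah and Segal, that distinguish homeomorphic closed simply connected 4-manifolds. They take values in finite-dimensional vector spaces over any field of positive characteristic, or in finite-dimensional super vector spaces over any field. We also prove that the remaining case is impossible. Every oriented four-dimensional TQFT with values in ordinary vector spaces of characteristic zero is semisimple, and so cannot distinguish homeomorphic manifolds.

## 1. Introduction

Manifolds are smooth, compact and oriented. Homeomorphisms and diffeomorphisms preserve orientation. An *exotic pair* is a pair of closed 4-manifolds that are homeomorphic but not diffeomorphic.

A *TQFT over a field $k$* is a symmetric monoidal functor $Z:\mathrm{Bord}_4\to\mathrm{Vect}_k$, defined on all closed 3-manifolds and all bordisms [At]. A *super TQFT* takes values in super vector spaces instead. In both cases every $Z(Y)$ is finite-dimensional.

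### The problem and what was known

Four-dimensional state sums were introduced in the hope of finding a TQFT that sees smooth structure [CF]. Faria Martins and Porter [FMP] showed that Yetter's state sum and its cohomological twistings are homotopy invariants. Increasingly general negative results are known.

- Unitary TQFTs cannot distinguish homotopy equivalent simply connected 4-manifolds (Freedman, Kitaev, Nayak, Slingerland, Walker and Wang [FKN+]).
- Call $Z$ *semisimple* if the algebra $Z(S^3)$ and the fusion algebra $Z(S^1\times S^2)$ are semisimple. Reutter [Re] proved that such a theory distinguishes no exotic pair. This covers unitary theories and theories that extend to linear categories on surfaces.
- Reutter and Schommer-Pries [RS] extended this to super TQFTs. For finite fundamental groups, they showed that semisimple theories detect exactly the stable diffeomorphism class.

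Reutter calls the construction of a TQFT sensitive to exotic smooth structure "a major open problem in quantum topology". The known positive results concern other settings. Unoriented theories distinguish certain non-orientable pairs that are not even stably diffeomorphic [RS, Hö]. Skein lasagna modules distinguish certain manifolds with boundary [RW]. Floer theories are not TQFTs in the above sense. Non-semisimple ribbon categories have been proposed as a source of examples [CGHP]. To my knowledge, no TQFT or super TQFT was known to distinguish an exotic pair, and no general obstruction was known without a semisimplicity hypothesis.

### Results

**Main Theorem.** *Let $k$ be a field. There is a TQFT over $k$ that distinguishes an exotic pair if and only if $\operatorname{char}k>0$. For every $k$ there is a super TQFT over $k$ that distinguishes an exotic pair.*

Both directions have stronger forms. Let $X$ be closed and connected, with $b_1=0$ and $b^+\ge2$. Write $SW(X,\mathfrak s)$ for its Seiberg–Witten invariants and $d(\mathfrak s)$ for the dimension of the moduli space. Put $H(X)=\operatorname{Hom}(H_2(X),\mathbb Z)$ and
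$$\mathcal S_X=\sum_{d(\mathfrak s)=0}SW(X,\mathfrak s)\,e^{c_1(\mathfrak s)}\in\mathbb Z[H(X)].$$
This is defined up to an overall sign. Call $X$ and $X'$ *SW-equivalent* if some group isomorphism $H(X)\to H(X')$ carries $\mathcal S_X$ to $\pm\mathcal S_{X'}$.

**Theorem A.** *Let $X_1,\dots,X_n$ be closed connected 4-manifolds with $H_1(X_i;\mathbb Z)=0$, with the same $b^+\geq 2$ and the same $b^-$. Suppose no two are SW-equivalent. For any field $k$ and any $z_1,\dots,z_n\in k$, there is a super TQFT over $k$ with $Z(X_i)=z_i$ for all $i$. If $\operatorname{char}k>0$, there is an ordinary TQFT with this property.*

For example, knot surgery on $K3$ using the torus knot $T(2,2j+1)$ gives a manifold $X_j$ homeomorphic to $K3$, and $\mathcal S_{X_j}$ has exactly $2j+1$ terms [FS]. So there is a TQFT over $\mathbb F_2$ that equals $1$ on $K3$ and $0$ on an exotic $K3$. For every $n$, there is a super TQFT over $\mathbb C$ that separates $n$ smooth structures on $K3$.

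**Theorem B.** *Every TQFT over a field of characteristic zero is semisimple. It takes equal values on stably diffeomorphic closed 4-manifolds, and hence on homeomorphic ones.*

The Main Theorem follows from these two results.

The theories of Theorem A are built from Seiberg–Witten invariants, so they give no new exotic pairs. They are necessarily non-semisimple, and I do not claim that they come from state sums.

### Method and credits

Section 2 shows that any invariant with finite-rank gluing matrices that vanishes when $b_1>0$ is a partition function. It starts from the universal construction of [BHMV]; compare the connection matrices of [FLS]. Section 4 proves the required finiteness for Seiberg–Witten invariants modulo $m$. Its inputs are theorems of Kronheimer–Mrowka and Bauer–Furuta, stated in Section 3.

Section 5 proves Theorem B and is independent of Sections 2–4. It adapts two familiar ideas. One is the use of symmetric groups to prove integrality of categorical dimensions [De]. The other is McKay's congruence proof of Cauchy's theorem, used for Hopf algebras in [KSZ].

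## 2. From finite rank to a TQFT

An *invariant* is a function on diffeomorphism classes of closed connected 4-manifolds. A *filling* of a closed connected 3-manifold $Y$ is a connected 4-manifold $A$ with an identification $\partial A=Y$. Below, $A$ denotes a filling of $Y$ and $B$ a filling of $-Y$.

A $k$-valued invariant $f$ has *finite rank* if, for every connected $Y$, the matrix $\big(f(A\cup_YB)\big)_{A,B}$ has finite rank. Every partition function has finite rank. Here is a partial converse.

**Theorem 2.1.** *Let $f$ be a $k$-valued invariant of finite rank such that $f(X)=0$ whenever $b_1(X)>0$. Then some super TQFT over $k$ agrees with $f$ on all closed connected manifolds. If $\operatorname{char}k>0$, so does some ordinary TQFT.*

*Proof.* **Step 1: gluing along trees.** Let $V(Y)$ be the vector space freely spanned by the fillings of $Y$, modulo the radical of the pairing $(A,B)\mapsto f(A\cup B)$. It is finite-dimensional, and the pairing identifies $V(-Y)$ with $V(Y)^*$.

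Let $W$ be connected, with boundary components $Y_1,\dots,Y_n$. Consider the function
$$(B_1,\dots,B_n)\longmapsto f(W\cup B_1\cup\dots\cup B_n)$$
on fillings $B_i$ of $-Y_i$. If all arguments except $B_i$ are fixed, their union with $W$ is a filling of $Y_i$. So the function descends to a multilinear form on the spaces $V(-Y_i)$. It therefore defines a tensor
$$V(W)\in V(Y_1)\otimes\dots\otimes V(Y_n).$$
For $n=0$ this tensor is $f(W)$. For a connected bordism we regard it as a linear map. It has three properties.

1. $V(Y\times I)$ is the identity, by definition.
2. If two different connected manifolds are glued along one boundary component $Y$, their tensors contract along $V(Y)$. To check this, cap off all the other boundary components. The two tensors become $[A]\in V(Y)$ and $[B]\in V(-Y)$, whose contraction is $f(A\cup B)$.
3. If $W$ contains a non-separating closed connected oriented hypersurface, then $V(W)=0$. Indeed, every way of capping off $W$ has $b_1>0$.

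**Step 2: an algebra that kills loops.** We choose a commutative Frobenius algebra $(F,\varepsilon)$ with $\varepsilon(1)=1$ and with handle element $h=0$. Recall that $\varepsilon(ha)$ is the trace, or supertrace, of multiplication by $a$.

- In characteristic $p$, take $F=k[\mathbb Z/p]$, with $\varepsilon$ the coefficient of the identity. All these traces are multiples of $p$.
- In super vector spaces, take the exterior algebra on two odd generators, with $\varepsilon(1)=\varepsilon(\theta_1\theta_2)=1$ and $\varepsilon(\theta_i)=0$. The form is nondegenerate because $\varepsilon$ is nonzero on the socle. All the supertraces vanish.

The two-dimensional theory defined by $F$ has value $1$ on $S^2$. It is zero on every connected bordism of positive genus. For a connected 4-dimensional bordism $W$ with $a$ incoming and $b$ outgoing components, let $F(W):F^{\otimes a}\to F^{\otimes b}$ be the map given by the connected surface of genus zero.

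**Step 3: the product.** For connected $Y$ and $W$, put
$$Z(Y)=V(Y)\otimes F,\qquad Z(W)=V(W)\otimes F(W).$$
Extend to disjoint unions by tensor products. This assignment preserves identities, tensor products and symmetries. It remains to check composition.

A component $W$ of a composite bordism is assembled according to a connected graph. The vertices are components of the two bordisms, and the edges are components of the middle 3-manifold.

If the graph is a tree, the $V$-factors compose to $V(W)$ by property 2. The surfaces glue to a surface of genus zero, so the $F$-factors compose to $F(W)$.

If the graph has a cycle, the surfaces glue to a surface of positive genus, so the composite of the linear maps is zero. An edge of the cycle is a non-separating hypersurface in $W$, so $Z(W)=0$ as well, by property 3.

Thus $Z$ is a symmetric monoidal functor. For closed connected $X$, we have $Z(X)=f(X)\varepsilon(1)=f(X)$. ∎

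## 3. Input from Seiberg–Witten theory

We use monopole Floer homology as in [KM]. Let $Y$ be connected, and let $X=A\cup_YB$ have $b_1=0$ and $b^+\ge2$. Removing balls gives cobordisms $A^\circ:S^3\to Y$ and $B^\circ:Y\to S^3$. Fix a homology orientation on each. Every sign $\pm$ in this section depends only on $A$, $B$ and the homology orientations.

Recall that $SW(X,\mathfrak s)$ is nonzero for only finitely many $\mathfrak s$, and vanishes identically if $b^+(X)$ is even. We use five further facts.

**(F1) Finite generation** [KM, §§3.1, 22.3, 35.1]. The group $\widehat{HM}_*(Y)$, summed over all spin$^c$ structures, is a finitely generated $\mathbb Z[U]$-module.

**(F2) Gluing when $b^+(B)\ge2$** [KM, §§3.5, 3.6, 27]. Let $\psi_{A,\mathfrak s_A}\in\widehat{HM}_*(Y)$ be the image of $1\in\widehat{HM}_*(S^3)$ under the map of $(A^\circ,\mathfrak s_A)$. If $b^+(B)\ge2$, the map $\overrightarrow{HM}(B^\circ,\mathfrak s_B)$, followed by evaluation on the generator $\check1$, is a homomorphism $\varphi_{B,\mathfrak s_B}:\widehat{HM}_*(Y)\to\mathbb Z$. The composition law gives
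$$\varphi_{B,\mathfrak s_B}(U^i\psi_{A,\mathfrak s_A})=\pm\sum_{\mathfrak s} SW(X,\mathfrak s).$$
The sum is over the $\mathfrak s$ that restrict to $\mathfrak s_A$ and $\mathfrak s_B$ and have $d(\mathfrak s)=2i$.

**(F3) Local coefficients** [KM, §§22, 33–35; see also LM]. For any local system on the configuration space of $Y$, there are complexes $\check C,\hat C$ and a chain map $j:\check C\to\hat C$. The map $j_*$ lies in a long exact sequence whose third term is $\overline{HM}_*$. The generators of the complexes do not depend on the local system. With suitable perturbations, only finitely many spin$^c$ structures $\mathfrak t$ have generators, and the following hold.

- If $c_1(\mathfrak t)$ is not torsion, then $\check C=\hat C$ has finitely many generators and $j$ is the identity.
- If $c_1(\mathfrak t)$ is torsion, the complexes are relatively $\mathbb Z$-graded, with finitely many generators in each degree. The map $j$ preserves degree, $\check C$ is bounded below, and $\hat C$ is bounded above.
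- In the torsion case, $\overline{HM}_*$ vanishes if the twisted homology of the torus $\mathbb T=H^1(Y;\mathbb R)/H^1(Y;\mathbb Z)$ vanishes. This follows from the spectral sequence of the finite filtration by Morse index on $\mathbb T$.

**(F4) Gluing with local coefficients** [KM, §§3.7–3.9, Proposition 3.9.3]. A real 1-cycle $\eta$ in $Y$ defines a local system $\Gamma_\eta$ with fibre $\mathbb R$. The weight of a path of configurations is the exponential of the integral of the first Chern form over $[0,1]\times\eta$. A 2-chain $\nu$ in a cobordism weights solutions in the same way, by integration over $\nu$. Each matrix entry of a differential or cobordism map is a finite signed sum of weights.

If $[\eta]\ne0$ in $H_1(Y;\mathbb R)$, then $j_*$ is an isomorphism. If moreover $\nu\subset A$ and $\nu'\subset B$ are real 2-chains with $\partial\nu=\eta=-\partial\nu'$, then
$$\mathcal S_X(\nu+\nu')=\pm\big\langle \check{HM}_\bullet(B^\circ;\Gamma_{\nu'})\;j_*^{-1}\;\widehat{HM}_\bullet(A^\circ;\Gamma_\nu)(1),\ \check1\big\rangle .$$
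Here a group ring element is viewed as a function by $e^c(h)=e^{\langle c,h\rangle}$. There is no condition on $b^+(A)$ or $b^+(B)$.

**(F5) Divisibility** [BF, Theorem 3.7; see also KKNY]. Suppose $b^+(X)=2\kappa+1\ge3$ and $d(\mathfrak s)=2i$. Then $SW(X,\mathfrak s)$ is divisible by the denominators of the coefficients of $x,\dots,x^i$ in $(\log(1+x)/x)^\kappa$.

**Lemma 3.1.** *Given $m\geq1$ and $n_+\ge2$, there is an $i_0$ such that $m$ divides $SW(X,\mathfrak s)$ whenever $b_1(X)=0$, $b^+(X)=n_+$ and $d(\mathfrak s)\ge2i_0$.*

*Proof.* By (F5), it suffices to show that the coefficients of $(\log(1+x)/x)^\kappa$ are $p$-adically unbounded for each prime $p$. By Weierstrass preparation, a nonzero series over $\mathbb Q_p$ with bounded coefficients has finitely many zeros in the open unit disc. This series vanishes at $\zeta-1$ for every nontrivial $p$-power root of unity $\zeta$. ∎

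## 4. Seiberg–Witten invariants modulo $m$ have finitely many states

Call a set-valued invariant $I$ *finite-state* if the following holds for every connected $Y$. The fillings of $Y$ and of $-Y$ can be divided into finitely many classes so that $I(A\cup B)$ depends only on the classes of $A$ and $B$. Any $k$-valued function of a finite-state invariant has finite rank, for every field $k$.

Fix an even integer $m>0$ and integers $n_+\ge2$ and $n_-\ge0$. Let $\mathcal X$ be the class of closed connected $X$ with
$$H_1(X;\mathbb Z/m)=0,\qquad b^\pm(X)=n_\pm .$$
For $X\in\mathcal X$, let $w_X$ be the image of $\mathcal S_X$ in $(\mathbb Z/m)[H(X)/m]$. Let $E_X\subset H(X)/m$ be the subgroup generated by its support. Define $I_m(X)$ to be the isomorphism class of the pair $(E_X,\pm w_X)$. For $X\notin\mathcal X$, put $I_m(X)=*$.

**Theorem 4.1.** *The invariant $I_m$ is finite-state.*

Fix $Y$ for the proof, which occupies §§4.1–4.3.

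### 4.1. Homological data

Fillings that occur in no decomposition $A\cup B\in\mathcal X$ form one class, which we set aside. For every other filling $A$, Mayer–Vietoris bounds the Betti numbers of $A$. It also shows that $H_1(Y;\mathbb Z/m)\to H_1(A;\mathbb Z/m)$ is onto. The same holds for $B$.

Choose an embedded wedge of circles $G\subset Y$ such that $L:=H_1(G)\to H_1(Y)$ is onto. For each spin$^c$ structure $\mathfrak t$ on $Y$, fix a representative and a unitary trivialisation of $\det\mathfrak t$ over $G$. Put
$$L_A=H_2(A,G)/\text{torsion},\qquad L_B=H_2(B,G)/\text{torsion},$$
with maps $\partial_A=\partial$ and $\partial_B=-\partial$ to $L$. Choose a basis of each $L_A$ and $L_B$.

Record the following data for $A$, and likewise for $B$:

- $\chi(A)$, $\sigma(A)$, $b^+(A)$ and $b_1(A)$;
- the kernel of $H_1(Y;\mathbb Z/m)\to H_1(A;\mathbb Z/m)$;
- the rank of $L_A$, and the matrix of $\partial_A$ modulo $m$.

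There are finitely many possibilities. The data determine whether $A\cup B\in\mathcal X$. Indeed, $\chi$ and $\sigma$ are additive, and $H_1(A\cup B;\mathbb Z/m)$ is the quotient of $H_1(Y;\mathbb Z/m)$ by the two kernels.

So fix classes $\mathcal A$ and $\mathcal B$ of fillings with constant data, such that $X=A\cup B\in\mathcal X$ for all $A\in\mathcal A$ and $B\in\mathcal B$. It suffices to subdivide $\mathcal A$ and $\mathcal B$ suitably, since we can then take a common refinement over the finitely many such pairs. The number
$$r=\operatorname{rank}\big(H_2(X)\to H_1(Y)\big)=b_1(Y)-b_1(A)-b_1(B)$$
is now fixed.

Let
$$P=\{(\nu,\nu')\in L_A\oplus L_B:\partial_A\nu=\partial_B\nu'\}.$$
Since $H_1(Y,G)=0$, the map $H_2(A,G)\oplus H_2(B,G)\to H_2(X,G)$ is onto. This has two consequences. First, $(\nu,\nu')\mapsto\nu+\nu'$ maps $P$ onto $H_2(X)/\text{torsion}$. Second, the cokernel of $\partial_A-\partial_B:L_A\oplus L_B\to L$ embeds in $H_1(X)$, so it is finite of order prime to $m$.

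Let $\mathcal O\subset\mathbb Q$ be the ring of fractions with denominator prime to $m$. Let $N,N_A,N_B,N_X$ be the results of applying $\operatorname{Hom}(-,\mathcal O)$ to $L,L_A,L_B,P$. The second consequence gives
$$N_X=(N_A\oplus N_B)\big/\{(\partial_A^*v,-\partial_B^*v):v\in N\}.\tag{1}$$
The chosen bases therefore identify $N_X/m$ with one fixed finite group, for all $A\in\mathcal A$ and $B\in\mathcal B$. By the first consequence, $H(X)/m$ injects into $N_X/m$.

It is thus enough to prove the following.

**Claim.** *After finite subdivision of $\mathcal A$ and $\mathcal B$, the image of $\mathcal S_X$ in $(\mathbb Z/m)[N_X/m]$ depends, up to sign, only on the classes of $A$ and $B$.*

If $n_+$ is even, then $\mathcal S_X=0$. So assume $n_+\ge3$.

### 4.2. The case $r=0$

Here $H_2(A;\mathbb R)\oplus H_2(B;\mathbb R)\to H_2(X;\mathbb R)$ is onto, so $b^+(A)+b^+(B)=n_+\ge3$. Exchanging the two sides if necessary, assume $b^+(B)\ge2$.

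Consider the matrix with rows $(A,\mathfrak s_A)$ for $A\in\mathcal A$, columns $(B,\mathfrak s_B)$ for $B\in\mathcal B$, and entries
$$\varphi_{B,\mathfrak s_B}(\psi_{A,\mathfrak s_A})\bmod m .$$
Let $S\subset\widehat{HM}_*(Y)$ be the $\mathbb Z[U]$-submodule generated by all these $\psi_{A,\mathfrak s_A}$. By (F1) it is finitely generated, so $S/(mS+U^{i_0}S)$ is finite. By (F2) and Lemma 3.1, every $\varphi_{B,\mathfrak s_B}$ vanishes modulo $m$ on $U^{i_0}S$. Hence the matrix has finitely many distinct rows, and therefore finitely many distinct columns.

For fixed $A$, only finitely many $\mathfrak s_A$ give a nonzero row. To see this, choose representatives $(B_i,\mathfrak s_i)$ of the distinct columns. If the row of $(A,\mathfrak s_A)$ is nonzero, then $\mathfrak s_A$ is the restriction of a spin$^c$ structure with nonzero invariant on one of the finitely many manifolds $A\cup B_i$. The same argument applies to $B$.

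For each $\mathfrak s_A$, identify $\mathfrak s_A|_Y$ with its fixed representative. The trivialisation over $G$ then gives a relative Chern class $c(\mathfrak s_A)\in N_A$. Define $c(\mathfrak s_B)\in N_B$ likewise.

If $\mathfrak s$ restricts to $\mathfrak s_A$ and $\mathfrak s_B$, then $c_1(\mathfrak s)=c(\mathfrak s_A)+c(\mathfrak s_B)$ in $N_X$. This is clear for the structure glued using the chosen identifications. The others differ from it by the image of $H^1(Y)\to H^2(X)$, which is torsion because $r=0$.

Now subdivide $\mathcal A$. For each nonzero row and each $x\in N_A/m$, record the number modulo $m$ of structures $\mathfrak s_A$ that have that row and satisfy $c(\mathfrak s_A)\equiv x$. Subdivide $\mathcal B$ in the same way, using columns. By (F2), the image of $\pm\mathcal S_X$ is
$$\sum_{\mathfrak s_A,\mathfrak s_B}\varphi_{B,\mathfrak s_B}(\psi_{A,\mathfrak s_A})\,e^{c(\mathfrak s_A)+c(\mathfrak s_B)}\in(\mathbb Z/m)[N_X/m].$$
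The recorded numbers determine this sum. This proves the Claim for $r=0$.

### 4.3. The case $r>0$

We first clear the denominators in (F4), uniformly in $A$ and $B$. We then show that they can be divided out again using only finite data.

Regard $H^1(Y;\mathbb Z)$ as a subgroup of $\operatorname{Hom}(L,\mathbb Z)\subset N$. Fix a finite set $\mathcal U\subset H^1(Y;\mathbb Z)$ of representatives of the nonzero classes modulo $m$. Put $\delta_u=e^{2u}-1$.

**Lemma 4.2.** *There are an integer $\ell\ge1$ and finite matrices $(g^u_{\alpha\beta})$ over $\mathbb Z[N]$, for $u\in\mathcal U$, all independent of $A$ and $B$, with the following property. There are elements $a_\alpha\in\mathbb Z[N_A]$ depending only on $A$, and $b_\beta\in\mathbb Z[N_B]$ depending only on $B$, such that*
$$\delta_u^{\ell}\,\mathcal S_X=\pm\sum_{\alpha,\beta}g^u_{\alpha\beta}\,a_\alpha\, b_\beta\quad\text{in }\mathbb Z[N_X]\tag{2}$$
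*whenever $u$ has nonzero image in $N_X$.*

*Proof.* For each $\mathfrak t$, choose a base configuration whose connection makes the trivialisation of $\det \mathfrak t$ over $G$ parallel. Choose a path from it to each generator of the Floer complexes. Regard $\eta\in L\otimes\mathbb R$ as a cycle carried by $G$, and use these paths to identify the fibres of $\Gamma_\eta$ with the fibre at the base point.

The weight of a trajectory is now the weight of a loop. The fundamental group of the configuration space is $H^1(Y;\mathbb Z)$. With a suitable sign convention, the loop $u$ has weight $e^{2\langle u,\eta\rangle}$. So all the complexes with coefficients $\Gamma_\eta$ are obtained by evaluating at $\eta$ the complexes of a single local system. Its fibre is
$$\Lambda=\mathbb Z[\operatorname{Hom}(L,\mathbb Z)],$$
and its monodromy is $u\mapsto e^{2u}$.

Similarly, the weight of a solution on $A^\circ$ is now the exponential of the Chern integral over $\nu$ of a connection that is trivial along $G$. This integral is linear in $\nu\in L_A\otimes\mathbb R$, and is an integer for $\nu\in L_A$. So the coefficient $a_\alpha$ of a generator $\alpha$ of $\hat C$, in the cycle representing $\widehat{HM}_\bullet(A^\circ;\Gamma_\nu)(1)$, is an element of $\mathbb Z[\operatorname{Hom}(L_A,\mathbb Z)]$ evaluated at $\nu$. In the same way, the map of $B^\circ$ followed by $\check 1$ takes a value $b_\beta\in\mathbb Z[\operatorname{Hom}(L_B,\mathbb Z)]$ on each generator $\beta$ of $\check C$.

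Now take coefficients in $\Lambda[\delta_u^{-1}]$. The element $u\in\pi_1\mathbb T$ acts trivially on the twisted homology of $\mathbb T$, while $\delta_u$ acts invertibly. So that homology vanishes, and $j$ is a quasi-isomorphism by (F3).

For torsion $\mathfrak t$, the cone of $j$ is therefore an acyclic complex of free modules over a ring of finite global dimension. Its modules of cycles are syzygies of arbitrarily high order, hence projective. So the cone is contractible, and $j$ has a degree-preserving homotopy inverse $g:\hat C\to\check C$. Since $\hat C$ is bounded above and $\check C$ is bounded below, $g$ has finitely many nonzero entries. For non-torsion $\mathfrak t$, take $g$ to be the identity.

Choose $\ell$ so that, for every $u\in\mathcal U$, the finite matrix $g^u=\delta_u^\ell g$ has entries in $\Lambda$.

Let $(\nu,\nu')\in P\otimes\mathbb R$ and $\eta=\partial_A\nu$, and suppose $\langle u,\eta\rangle\ne0$. Then $g$ can be evaluated at $\eta$, and it induces $j_*^{-1}$. By (F4), the two sides of (2) agree at $(\nu,\nu')$. Such points are dense in $P\otimes\mathbb R$, and distinct exponentials are linearly independent. This proves (2). ∎

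**Lemma 4.3.** *Let $K$ be a finitely generated free $\mathcal O$-module, and let $u\in K$ have order $m$ in $K/m$. If $\xi\in(\mathbb Z/m)[K/m^{\ell+1}]$ satisfies $\delta_u^\ell\xi=0$, then its image in $(\mathbb Z/m)[K/m]$ is zero.*

*Proof.* Suppose $i\ge1$ and $\xi'\in(\mathbb Z/m)[K/m^{i+1}]$ is killed by $\delta_u$. Since $m$ is even, its coefficients are invariant under translation by $m^iu$. This translation preserves the fibres of $K/m^{i+1}\to K/m^i$, and all its orbits have size $m$. So $\xi'$ maps to zero in $(\mathbb Z/m)[K/m^i]$. Apply this to the image of $\delta_u^{i-1}\xi$, for $i=\ell,\dots,1$ in turn. ∎

We cannot apply this lemma directly to $N_X$, where $u$ may be highly divisible. Instead let $K$ be the image of $N$ in $N_X$. It is a free $\mathcal O$-module, and (1) gives
$$K=N/(\ker\partial_A^*+\ker\partial_B^*),\qquad N_X/K=N_A/\partial_A^*N\ \oplus\ N_B/\partial_B^*N.\tag{3}$$

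An element of $\ker\partial_A^*$ vanishes on $\ker(L\to H_1(A))$, so it lies in $H^1(Y;\mathcal O)$. The same holds for $B$. Since $H^1(Y;\mathcal O)$ is a direct summand of $N$, its image is a direct summand of $K$. This image has rank $r>0$. Hence some $u\in\mathcal U$ has order $m$ in $K/m$.

Put $m'=m^{\ell+1}$. For each $A$, choose representatives of the cosets of $\partial_A^*N$ in $N_A$. Write each $c\in N_A$ as
$$c=\rho_A(c)+\partial_A^*v_A(c),$$
where $\rho_A(c)$ is the representative and $v_A(c)\in N$ is any suitable choice. Define a map of sets
$$\theta_A:N_A\to N_A/m\times N/m',\qquad c\mapsto(\rho_A(c),v_A(c)).$$

Subdivide $\mathcal A$ by recording two further finite data:

- the image of $\ker\partial_A^*$ in $N/m'$;
- the finitely many elements $(\theta_A)_*a_\alpha\in(\mathbb Z/m)[N_A/m\times N/m']$.

Do the same for $\mathcal B$, and fix a pair of the resulting classes. By (3), $K/m'$ is now a fixed quotient of $N/m'$. So we can use one $u$ for all pairs $(A,B)$ in these classes.

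For $c=c_A+c_B\in N_X$, put $\rho(c)=\rho_A(c_A)+\rho_B(c_B)$. By (3), this depends only on the coset $c+K$. Define
$$\theta:N_X\to N_X/m\times K/m',\qquad c\mapsto(\rho(c),\,c-\rho(c)).$$
This map commutes with translation by $K$, acting on the second factor of the target. Also, $\theta(c_A+c_B)$ is the sum of the images of $\theta_A(c_A)$ and $\theta_B(c_B)$. Applying $\theta_*$ to (2) therefore gives
$$\delta_u^\ell\;\theta_*\mathcal S_X=\pm\sum_{\alpha,\beta}g^u_{\alpha\beta}\;(\theta_A)_*a_\alpha\;(\theta_B)_*b_\beta$$
in $(\mathbb Z/m)[N_X/m\times K/m']$.

Up to sign, the right side is determined by the recorded data. Take two pairs $(A,B)$ with these data and normalise their signs. The difference of their elements $\theta_*\mathcal S_X$ is killed by $\delta_u^\ell$. By Lemma 4.3, applied over each point of $N_X/m$, the two elements have the same image in $(\mathbb Z/m)[N_X/m\times K/m]$.

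Finally, the addition map $N_X/m\times K/m\to N_X/m$ sends $\theta(c)$ to $c$ modulo $m$. This proves the Claim for $r>0$, and with it Theorem 4.1. ∎

### 4.4. Proof of Theorem A

Take $n_\pm=b^\pm(X_i)$, so that every $X_i$ lies in $\mathcal X$ for every $m$. We show that $I_m$ separates the $X_i$ when $m=q!$ and $q$ is large.

Suppose instead that two of them, $X$ and $X'$, have $I_m(X)=I_m(X')$ for infinitely many factorials $m$. Let $C$ and $C'$ be the supports of $\mathcal S_X$ and $\mathcal S_{X'}$. For large $m$, reduction modulo $m$ is injective on $C$ and on $C'$. It is also injective on the finite set consisting of zero, the coefficients, and their negatives. The equality of invariants then gives a bijection $\beta:C\to C'$ that matches coefficients up to a common sign and satisfies
$$\sum_{c\in C} n_c\,c\in mH(X)\iff\sum_{c\in C} n_c\,\beta(c)\in mH(X')\qquad(n_c\in\mathbb Z).$$

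A single $\beta$ works for infinitely many factorials. Multiplying the $n_c$ by a suitable integer shows that the equivalence then holds for every positive integer $m$.

So $\beta$ extends to an isomorphism between the spans of $C$ and $C'$ that preserves divisibility in the ambient groups. It therefore extends to their saturations. These are direct summands of free abelian groups of equal rank, so $\beta$ extends to an isomorphism $H(X)\to H(X')$. Thus $X$ and $X'$ are SW-equivalent, a contradiction.

Fix an even $m$ for which $I_m$ separates the $X_i$. Put $f(X)=z_i$ if $I_m(X)=I_m(X_i)$, and $f(X)=0$ if there is no such $i$. By Theorem 4.1, $f$ has finite rank. It vanishes outside $\mathcal X$, and in particular when $b_1>0$. Theorem 2.1 now gives the required theories. ∎

## 5. Characteristic zero

Let $Z$ be an ordinary TQFT over a field $k$ of characteristic zero. Extending scalars, we may assume that $k$ is algebraically closed. The notation in this section is independent of Section 4.

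The space $R=Z(S^3)$ is a commutative Frobenius algebra. A closed connected $X$, with a ball removed, defines an element $[X]\in R$. We have $[X\#X']=[X][X']$, and $Z(X)$ is the counit of $[X]$. The main step is the following.

**Proposition 5.1.** *The element $[S^1\times S^3]\,[S^2\times S^2]$ is a unit of $R$.*

Let $Z'=Z(S^1\times-)$, a three-dimensional TQFT. Its Frobenius algebra $Z'(S^2)$ is the fusion algebra of $Z$. Put $D(Y)=\dim Z(Y)$. Then
$$D(Y)=Z'(Y).$$
This is where both hypotheses on the target matter. In positive characteristic, or for super vector spaces, $Z'(Y)$ does not determine the dimension.

For connected $Y$ and $M$, the integer $D(Y^{\#n}\#M)$ is a fixed linear functional applied to the $n$-th power of an element of $Z'(S^2)$. This sequence satisfies a monic linear recurrence over $k$, and hence one over $\mathbb Q$. So there is a constant $C=C(Y,M)$ with
$$D(Y^{\#n}\#M)\le C^n\qquad(n\ge1).\tag{4}$$

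To *insert* a vector at a point or along a framed circle means to delete a tubular neighbourhood and evaluate the theory with that vector on the new boundary.

### 5.1. A vanishing lemma

Let $P$ be a surface of genus one with two boundary circles $c_1,c_2$. Let $\gamma\subset P$ be a non-separating simple closed curve. Put
$$M_0=\partial(P\times D^2)\cong\#^3(S^1\times S^2).$$
We view $\gamma$ as lying in a page $P\times\{\mathrm{pt}\}$, with the page framing.

Let $x\in Z'(T^2)$, and let $\alpha$ be an oriented simple closed curve in a closed connected surface $\Sigma$. Write $x_\alpha\in\operatorname{End}Z'(\Sigma)$ for the operator obtained by inserting $x$ along $\alpha\times\{\frac12\}\subset\Sigma\times I$.

**Lemma 5.2.** *Suppose that $x_\alpha$ is nilpotent for all $(\Sigma,\alpha)$. Insert $x$ along $\gamma\subset M_0$, and insert any $y\in Z'(S^2)$ at a point. Then the resulting value of $Z'$ is zero.*

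*Proof.* Let $f$ be the class of the circle factor in $P\times S^1$. For $j\in\mathbb Z$, let $M_j$ be the Dehn filling of $P\times S^1$ with meridians $f+jc_1$ and $f-jc_2$. For $j=0$ this is $M_0$. Let $F(j)$ be the value of $Z'$ on $M_j$ with the two insertions.

The gluing maps for successive $j$ differ by fixed Dehn twists. So $F(j)=\omega(S^jv)$ for a vector $v$, a functional $\omega$ and an invertible operator $S$ on $Z'(T^2)^{\otimes2}$. By Cayley–Hamilton, the identity is a linear combination of positive powers of $S$. It therefore suffices to prove that $F(j)=0$ for $j\ge1$.

Choose $g:P\to S^1$ equal to $1$ near $\gamma$, with degree $-1$ on $c_1$ and degree $1$ on $c_2$. The map $(a,z)\mapsto g(a)z^j$ fibres $P\times S^1$ over $S^1$. Its fibres meet each boundary torus in a meridian of the filling. So it extends to a fibration of $M_j$. The fibre $\Sigma$ is connected, because the class of the fibration is primitive.

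The torus $\gamma\times S^1$ meets $\Sigma$ in disjoint curves $\gamma_1=\gamma,\dots,\gamma_j$, which the monodromy permutes cyclically. Hence
$$F(j)=\operatorname{tr}(y_\Sigma\,\Phi\,x_{\gamma_1}),$$
where $\Phi$ is the monodromy operator and $y_\Sigma$ inserts $y$. The $x_{\gamma_i}$ are commuting nilpotent operators, and conjugation by $\Phi$ permutes them. The operator $y_\Sigma$ commutes with them and with $\Phi$. So $y_\Sigma\Phi x_{\gamma_1}$ is nilpotent, and its trace is zero. ∎

### 5.2. A uniform bound for lens spaces

For $q\in\mathbb Z$, let $L_q$ be the open book whose page is an annulus and whose monodromy is the $q$-th power of the Dehn twist. Thus $L_0=S^1\times S^2$ and $L_1=S^3$. In general $\pi_1L_q=\mathbb Z/q$ and $L_{-q}=-L_q$.

**Lemma 5.3.** *There is a constant $C$ such that $D\big((L_q\#-L_q)^{\#n}\big)\le C^n$ for all $q\in\mathbb Z$ and all $n\ge1$.*

*Proof.* Let $v\in Z'(T^2)$ be the vector of the solid torus, and let $T$ be the operator of the Dehn twist along its longitude. By the surgery description of Dehn twists, and with a suitable sign convention,
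$$(T^qv)_\alpha=\tau_\alpha^q,$$
where $\tau_\alpha$ is the operator of the Dehn twist along $\alpha$. In particular, any polynomial that annihilates $T$ annihilates every $\tau_\alpha$.

The group $SL_3(\mathbb Z)$ acts on $Z'(T^2)=Z(T^3)$, and $T$ is the image of an elementary matrix. So $T$ is the commutator of two operators that commute with $T$. Taking determinants on each generalised eigenspace of $T$ shows that its eigenvalues are roots of unity. Choose $N\ge1$ such that $T^N-1$ is nilpotent.

For $x=(T^{q+N}-T^q)v$, every operator $x_\alpha=\tau_\alpha^q(\tau_\alpha^N-1)$ is then nilpotent.

Inserting $T^qv$ along $\gamma\subset M_0$ gives the open book with page $P$ whose monodromy is the $q$-th power of the twist along $\gamma$. This open book is $L_q\#H$, where $H=\#^2(S^1\times S^2)$. Indeed, two arcs disjoint from $\gamma$ cut $P$ down to an annulus around $\gamma$, and they sweep out two jointly non-separating spheres.

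Apply Lemma 5.2, with $y$ the vector of a punctured connected 3-manifold $M$. We obtain
$$D(L_{q+N}\#H\#M)=D(L_q\#H\#M).$$
Changing one summand at a time, we see that $D((L_q\#L_{-q})^{\#n}\#H)$ depends only on $n$ and on $q$ modulo $N$. By (4), it is at most $C^n$ for a single constant $C$.

Finally, $D(Y)\le D(Y\#(S^1\times S^2))$ for every connected $Y$. This holds because a cancelling pair of 1- and 2-handles factors the cylinder on $Y$ through $Y\#(S^1\times S^2)$. So we may drop $H$. ∎

### 5.3. Integrality

Fix an algebra homomorphism $\lambda:R\to k$, and write $\lambda(X)=\lambda([X])$. This invariant is multiplicative under connected sum. Its gluing matrix along $Y$ factors through $Z(Y)$, so it has rank at most $D(Y)$.

For connected $Y$, let $Y^\circ$ be the complement of an open ball. Let $\operatorname{Mod}(Y^\circ)$ be its mapping class group relative to the boundary. For $\phi\in\operatorname{Mod}(Y^\circ)$, let $O(\phi)$ be the closed 4-manifold obtained by gluing $S^2\times D^2$ to the mapping torus of $\phi$. Put $t(\phi)=\lambda(O(\phi))$.

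The manifold $O(\phi\psi)$ is a union of two copies of $Y^\circ\times I$ along $Y\#-Y$. One half of the boundary is glued by $\phi$ and the other by $\psi$. Absorbing $\phi$ into one filling and $\psi$ into the other gives
$$\operatorname{rank}\big(t(\phi\psi)\big)_{\phi,\psi}\le D(Y\#-Y).\tag{5}$$

Let $\rho\in\operatorname{Mod}(Y^\circ)$ be the boundary twist, defined in a collar by the nontrivial loop in $SO(3)$. It is trivial if the rotation of $\partial Y^\circ$ about an axis extends to a circle action on $Y^\circ$. This holds for $L_q$, using the circle subgroup of its torus action that fixes the core of a Heegaard solid torus. It also holds for $\partial(Q\times D^2)$, for any connected surface $Q$ with boundary, by rotating $D^2$.

**Lemma 5.4.** *Suppose $\rho=1$ in $\operatorname{Mod}(Y^\circ)$. Let $p\ge1$, let $\phi^p=1$, and let $\zeta\in k$ satisfy $\zeta^p=1$. Then*
$$z=\frac1p\sum_{a=0}^{p-1}\zeta^{a}\,t(\phi^a)$$
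*is an integer. Moreover, $|z|<n$ whenever $n\geq1$ and $n!>D((Y\#-Y)^{\#n})$.*

*Proof.* Build $(Y^{\#n})^\circ$ from $D^3$ by replacing $n$ small round balls with copies of $Y^\circ$. The space of unordered configurations of $n$ points in the interior of $D^3$ has fundamental group $S_n$. Moving the small balls by translations, and applying $\phi$ in the copies of $Y^\circ$, gives a homomorphism
$$(\mathbb Z/p)^n\rtimes S_n\to\operatorname{Mod}((Y^{\#n})^\circ).$$
We claim that
$$t\big((a_1,\dots,a_n)\sigma\big)=\prod_{\text{cycles }c\text{ of }\sigma}t\big(\phi^{\sum_{i\in c}a_i}\big).\tag{6}$$

The open book on the left is obtained from $S^4=D^3\times S^1\cup S^2\times D^2$ as follows. The small balls sweep out neighbourhoods of disjoint circles, one for each cycle $c$. Each neighbourhood is replaced by the mapping torus of $\phi^{\sum_{i\in c}a_i}$. Every link of circles in $S^4$ is trivial, so the result is a connected sum of open books, one for each cycle. The two possible framings of a circle give monodromies that differ by $\rho=1$. This proves (6).

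Extend $t$ linearly to the group algebra. The element
$$e=p^{-n}\sum_{a_1,\dots,a_n}\zeta^{a_1+\dots+a_n}(a_1,\dots,a_n)$$
is an idempotent that commutes with $S_n$. By (6), $t(e\sigma)=z^{\operatorname{cyc}(\sigma)}$, where $\operatorname{cyc}$ counts cycles. So by (5), the $n!\times n!$ matrix
$$\big(z^{\operatorname{cyc}(\sigma\tau^{-1})}\big)_{\sigma,\tau\in S_n}$$
has rank at most $D((Y\#-Y)^{\#n})$.

This is the matrix of multiplication by $\sum_\sigma z^{\operatorname{cyc}(\sigma)}\sigma$ on $k[S_n]$. By Jucys' formula [Ju], that element acts on the irreducible representation of a Young diagram as the scalar $\prod(z+j-i)$, taken over the boxes $(i,j)$. So the matrix is invertible unless $z$ is an integer with $|z|<n$. By (4), the rank bound is less than $n!$ for large $n$. ∎

Let $X_q=\partial(L_q^\circ\times D^2)$, the open book of the identity of $L_q^\circ$. Put $s_q=\lambda(X_q)$. We have
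$$X_1=S^4,\qquad X_0=(S^1\times S^3)\#(S^2\times S^2).$$

**Lemma 5.5.** *The sequence $(s_q)_{q\in\mathbb Z}$ is integer-valued and periodic.*

*Proof.* Choose $n$ with $n!>C^n$, for the constant $C$ of Lemma 5.3. Lemma 5.4 with $p=1$ shows that every $s_q$ is an integer of absolute value less than $n$.

The manifold $X_q$ is obtained by gluing two fixed manifolds along $T^3$, using the $q$-th power of a fixed diffeomorphism. So $s_q$ is a matrix coefficient of the $q$-th power of an invertible operator. It therefore satisfies a linear recurrence that can be run in both directions. Such a sequence is periodic if it takes finitely many values. ∎

### 5.4. A congruence

**Lemma 5.6.** *For every odd prime $p$, we have $s_p\equiv s_0^{\,p-1}\pmod p$.*

*Proof.* We first note that surgery on $S^1\times S^3$, along a circle representing $p$ times a generator, always gives $X_p$. The handle decomposition of $L_p^\circ\times D^2$ shows that $X_p$ is such a surgery. The circle is unique up to isotopy, and it has two framings.

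A spin structure on $S^1\times S^3$ singles out one of these framings. Since $p$ is odd, the two spin structures single out different ones. The diffeomorphism of $S^1\times S^3$ defined by the nontrivial loop in $SO(4)$ exchanges the spin structures. So it exchanges the framings, and the two surgeries agree.

Let $Q$ be $S^2$ with $p$ small discs removed, equally spaced along the equator. Let $r$ be the rotation of $Q$ by $2\pi/p$. It acts on
$$Y=\partial(Q\times D^2)\cong\#^{p-1}(S^1\times S^2).$$
Remove an invariant ball around a fixed point of $Y$ lying over the north pole, and undo the rotation in a collar. This gives $\phi\in\operatorname{Mod}(Y^\circ)$ with $\phi^p=\rho=1$.

We claim that $O(\phi^a)=X_p$ when $p\nmid a$. The manifold $O(\phi^a)$ bounds a 5-manifold built from the mapping torus of $r^a$ on $Q\times D^2$. One attaches a 2-handle along the circle traced by the chosen fixed point.

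Now $Q\times D^2$ consists of two invariant 0-handles, at the poles, and $p$ 1-handles that $r^a$ permutes cyclically. So the mapping torus consists of two copies of $S^1\times D^4$ joined by a round handle $S^1\times D^1\times D^3$. Each end of the round handle winds $p$ times around its copy of $S^1\times D^4$. The round handle is the union of a 1-handle and a 2-handle.

The additional 2-handle turns the northern $S^1\times D^4$ into a ball, which cancels the connecting 1-handle. What remains is $S^1\times D^4$ with one 2-handle attached along $p$ times a generator. Its boundary is $X_p$, as claimed.

Thus $t(\phi^a)=s_p$ for $p\nmid a$. Also $t(1)=s_0^{p-1}$, by (6) applied to the identity of $S^1\times S^2$. Lemma 5.4 with $\zeta\ne1$ now shows that $(s_0^{p-1}-s_p)/p$ is an integer. ∎

*Proof of Proposition 5.1.* By Dirichlet's theorem, there is an odd prime $p$ congruent to $1$ modulo the period of $(s_q)$. Then $s_p=s_1=1$, so $s_0\ne0$ by Lemma 5.6. Thus no algebra homomorphism $\lambda:R\to k$ vanishes on $[X_0]=[S^1\times S^3][S^2\times S^2]$. Since $R$ is a finite-dimensional commutative algebra over an algebraically closed field, $[X_0]$ is a unit. ∎

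### 5.5. Proof of Theorem B

**Stable invariance.** Suppose that closed connected manifolds $X$ and $X'$ become diffeomorphic after connected sum with $n$ copies of $S^2\times S^2$. Then
$$[X][S^2\times S^2]^n=[X'][S^2\times S^2]^n .$$
By Proposition 5.1, $[X]=[X']$, and hence $Z(X)=Z(X')$. By Gompf's theorem [Go], homeomorphic closed oriented smooth 4-manifolds are stably diffeomorphic. Disconnected manifolds are handled one component at a time.

**The algebra $R$.** Its handle element is $h=[S^1\times S^3]$. If $a\in R$ is nilpotent, then $\varepsilon(hab)=\operatorname{tr}(ab)=0$ for all $b$, so $ha=0$. Since $h$ is a unit, $a=0$. Thus $R$ is semisimple.

**The fusion algebra.** Let $a\in Z(S^1\times S^2)$ be nilpotent. Let $x\in Z'(T^2)$ be the vector of $S^1\times(\text{solid torus})$, with $a$ inserted along $\{\mathrm{pt}\}\times\text{core}$. Insertions along parallel circles multiply in the fusion algebra, so every $x_\alpha$ is nilpotent. Let $y\in Z(S^1\times S^2)$ be the vector of $D^2\times S^2$, with an element $b\in R$ inserted at a point.

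With these choices, Lemma 5.2 says that $Z$ vanishes on
$$\partial(M_0^\circ\times D^2)=\#^3\big((S^1\times S^3)\#(S^2\times S^2)\big),$$
with $a$ inserted along $\gamma$ and $b$ at a point. The decomposition can be chosen so that $\gamma$ is homotopic, and hence isotopic, to the circle $S^1\times\{\mathrm{pt}\}$ of the first $S^1\times S^3$.

Take $b=[S^1\times S^3]^{-2}[S^2\times S^2]^{-3}$, which cancels the other summands. Then $Z$ vanishes on $S^1\times S^3$ with $a$ inserted along $S^1\times\{\mathrm{pt}\}$. The framing does not matter, by the first part of the proof of Lemma 5.6. This value is therefore the counit of $a$.

So the counit of the fusion algebra vanishes on its nilradical. The nilradical is an ideal and the Frobenius form is nondegenerate, so the nilradical is zero. Hence the fusion algebra is semisimple. ∎
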